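\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\ba}{\backslash}
\newcommand{\sm}{\smallsetminus}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
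\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Bad}{Bad}

\begin{document}

\title[Unipotent invariant measures for Anosov subgroups]{Ratner's measure rigidity fails for Anosov subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a Zariski dense Borel Anosov subgroup of a semisimple real algebraic group $G$. We show that the classification of horospherical invariant measures by Choi and Kim does not extend to a Ratner-type theorem on $\Ga\ba G$. For every Zariski dense Hitchin subgroup of $\PSL(d,\R)$, $d\ge3$, a unipotent group of codimension one in the maximal one has uncountably many ergodic invariant Radon measures whose supports are minimal and transversally Cantor. In products of the groups $\SO^\circ(d_i,1)$ the same holds for one-parameter unipotent flows, under conditions which are necessary up to a boundary case.

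We also classify the horospherical invariant measures on the whole of $\Ga\ba G$ when $\Ga$ is Hitchin, or more generally hyperconvex. This classification fails for a Zariski dense Borel Anosov subgroup of $\SL(7,\R)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Unipotent flows on homogeneous spaces are rigid: by Ratner's theorem \cite{Rat91}, each ergodic invariant probability measure is the homogeneous measure on a closed orbit of a subgroup. In infinite volume the relevant measures are Radon rather than finite, and it is a basic problem to decide how much of this rigidity survives. We address the problem for \emph{Anosov subgroups} in higher rank.

Throughout, $G$ is a connected semisimple real algebraic group, $P=MAN$ is a minimal parabolic subgroup, and $\F:=G/P$. A Zariski dense discrete subgroup $\Ga<G$ has a limit set $\La\subset\F$ and a limit cone $\cL_\Ga\subset\fa^+$, and
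$$
\E_\Ga:=\{[g]\in\Ga\ba G: gP\in\La\}
$$
is the unique $P$-minimal subset of $\Ga\ba G$ \cite{Ben97}.

For lattices, Ratner's theorem was preceded by the case of the maximal horospherical subgroup $N$, due to Furstenberg, Veech and Dani (\cite{Fur73}, \cite{Vee77}, \cite{Dan81}). The infinite-volume theory began with the same case. For convex cocompact subgroups in rank one, the $N$-invariant measures were classified by Burger, Roblin and Winter (\cite{Bur90}, \cite{Rob03}, \cite{Win15}); see (\cite{Sar04}, \cite{LL22}) for some geometrically infinite groups. Apart from closed orbits, one finds only \emph{Burger--Roblin measures}. These are the $N$-invariant and $P$-quasi-invariant measures built from conformal measures on $\La$.

In higher rank, convex cocompact subgroups are replaced by Anosov\footnote{In this paper, Anosov always means Anosov with respect to $P$, i.e., Borel Anosov.} subgroups (\cite{Lab06}, \cite{GW12}). After work of Edwards--Lee--Oh \cite{ELO23}, Lee--Oh (\cite{LO23}, \cite{LO24a}) and Landesberg--Lee--Lindenstrauss--Oh \cite{LLLO23}, Choi and Kim proved the following.

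\begin{theorem}[{\cite[Theorem 1.4]{CK25}, \cite[Theorem 1.6]{CK26}}]\label{thm:CK}
Let $\Ga<G$ be Zariski dense and Anosov. Up to a constant multiple, every $N$-invariant ergodic Radon measure on $\E_\Ga$ is the restriction of a Burger--Roblin measure to a $P^\circ$-minimal subset. If $G$ is a product of rank-one groups, every other $N$-invariant ergodic Radon measure on $\Ga\ba G$ is supported on a closed $NM$-orbit.
\end{theorem}

Two questions separate this theorem from those of Ratner and Dani. The first concerns smaller unipotent groups. An analogue of Ratner's theorem should say that an ergodic measure either lives on a closed orbit of the acting group, or is of Burger--Roblin type on a closed orbit of a larger group. Lee and Oh asked for such a statement for hyperbolic manifolds with Fuchsian ends, where its topological counterpart is known (\cite{MMO16}, \cite{LO24b}); see also (\cite{MO15}, \cite{MS19}). Any statement of this kind would answer the following affirmatively.

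\begin{question}\label{q:Ratner}
Let $\Ga<G$ be Zariski dense and Anosov, and let $U<N$ be connected. If a $U$-invariant ergodic Radon measure on $\E_\Ga$ is not supported on a closed $U$-orbit, is it quasi-invariant under a connected group larger than $U$?
\end{question}

The second concerns the complement of $\E_\Ga$, which is left open in \cite[Remark 1.7]{CK26}.

\begin{question}\label{q:Dani}
Let $\Ga<G$ be Zariski dense and Anosov. Is every $N$-invariant ergodic Radon measure on $\Ga\ba G$ which is not supported on $\E_\Ga$ supported on a closed orbit?
\end{question}

\subsection{Main results for unipotent actions}

We answer Question \ref{q:Ratner} negatively. The counterexamples do not require specially built groups: they occur throughout two standard families of Anosov subgroups. Recall that $U$-invariant closed sets and Radon measures on $\Ga\ba G$ correspond to $\Ga$-invariant ones on $G/U$.

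\begin{definition}\label{def:exotic}
A non-zero $U$-invariant ergodic Radon measure on $\Ga\ba G$ is \emph{exotic} if its support is $U$-minimal and the corresponding subset of $G/U$ is locally homeomorphic to the Cantor set.
\end{definition}

The support of an exotic measure is thus an orbit closure which is not a manifold. Every $U$-orbit is null, and no connected group larger than $U$ preserves the support, let alone the measure class. So one exotic measure rules out both a measure classification and an orbit closure classification of Ratner type.

For Hitchin subgroups, rigidity fails already in codimension one. Here $N$ is the group of upper triangular unipotent matrices.

\begin{theorem}\label{thm:Hitchin}
Let $\Ga<\PSL(d,\R)$, $d\ge3$, be any Zariski dense Hitchin subgroup, and let $1\le p<q\le d-1$. For a suitable choice of sign, the group
$$
U=\{n\in N: n_{p,p+1}=\pm\, n_{q,q+1}\}
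$$
has uncountably many exotic measures on $\E_\Ga$, even up to scaling and translation by the normalizer of $U$.
\end{theorem}

Next let $G=\prod_{i=1}^r\SO^\circ(d_i,1)$ with $r\ge2$ and $d_i\ge2$, and let $U<N$ be a one-parameter subgroup. Let $v_U\in\fa=\R^r$ have $i$-th coordinate $1$ if $U$ projects non-trivially to the $i$-th factor, and $0$ otherwise. We call $U$ \emph{compatible} with $\Ga$ if some three distinct points of $\La$ have the form $gP,\ gw_0P,\ guw_0P$ with $g\in G$ and $u\in U$, where $w_0$ is the longest Weyl element. For $v_U=(1,\dots,1)$ this is only a condition on orientations in the factors with $d_i=2$, and it is automatic if there is at most one such factor.

\begin{theorem}\label{thm:product}
Let $G$ and $U$ be as above, and let $\Ga<G$ be any Zariski dense Anosov subgroup.
\begin{enumerate}
\item If $v_U\notin\cL_\Ga$ or $U$ is not compatible with $\Ga$, then every $U$-invariant ergodic Radon measure on $\Ga\ba G$ is supported on a closed $U$-orbit.
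\item If $v_U\in\inte\cL_\Ga$ and $U$ is compatible with $\Ga$, then $U$ has uncountably many exotic measures on $\E_\Ga$, even up to scaling and translation by the normalizer of $U$.
\end{enumerate}
\end{theorem}

We do not treat the case $v_U\in\partial\cL_\Ga$. Apart from it, a unipotent flow on these spaces is measure rigid only when all of its ergodic measures sit on single orbits. The simplest instance of (2) is the diagonal horocycle flow on
$$
(\rho_1\times\rho_2)(\pi_1S)\ba\big(\PSL(2,\R)\times\PSL(2,\R)\big),
$$
for any two distinct points $\rho_1,\rho_2$ of the Teichm\"uller space of a closed oriented surface $S$.

\subsection{Beyond the minimal set}

The answer to Question \ref{q:Dani} depends on $\Ga$. It is affirmative for \emph{hyperconvex} Anosov subgroups (Definition \ref{def:hyper}), which include all Hitchin subgroups and all Anosov subgroups of products of rank-one groups. For these we obtain the full analogue of Dani's theorem, on the whole space and for every horospherical subgroup.

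\begin{theorem}\label{thm:Dani}
Let $\Ga<G$ be a Zariski dense hyperconvex Anosov subgroup, and let $U$ be the unipotent radical of a parabolic subgroup containing $P$. For a non-zero $U$-invariant ergodic Radon measure $\mu$ on $\Ga\ba G$, one of the following holds:
\begin{enumerate}
\item $\mu$ is supported on a closed $U$-orbit;
\item $U=N$ and, up to a constant multiple, $\mu$ is the restriction of a Burger--Roblin measure to a $P^\circ$-minimal subset of $\E_\Ga$.
\end{enumerate}
\end{theorem}

What is new here is the reduction to $\E_\Ga$ (Theorem \ref{thm:reduction}); on $\E_\Ga$ we quote Theorem \ref{thm:CK}. Without hyperconvexity, even the maximal horospherical action need not be rigid.

\begin{theorem}\label{thm:SL7}
There is a Zariski dense Anosov subgroup $\Ga<\SL(7,\R)$ such that the maximal horospherical subgroup $N$ has an exotic measure on $\Ga\ba\SL(7,\R)$.
\end{theorem}

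\begin{remark}
The closest earlier work is by Dal'Bo--Farre--Landesberg--Minsky \cite{DFLM25}. They built geometrically infinite hyperbolic surfaces with non-trivial horocyclic minimal sets and with conservative invariant Radon measures that are singular under the geodesic flow. Their groups are infinitely generated and are tailored to the desired orbit. In higher rank, Dey--Oh \cite{DO25} found Hitchin manifolds containing geodesic planes with fractal closures. For the failure of Ratner's theorems on strata of translation surfaces, see Chaika--Smillie--Weiss \cite{CSW20}.
\end{remark}

\subsection{On the proof}

Exotic measures are obtained as limits of measures on closed orbits. We repeatedly replace a closed $U$-orbit by a nearby one that makes the same visits to a given compact set twice. Nested doubling of this kind goes back to Glimm and Effros (\cite{Gli61}, \cite{Eff65}), and it produces $\sigma$-finite ergodic measures in great generality. Those measures are usually not locally finite; for a uniform lattice, Ratner's theorem forbids it. The main point is therefore to double an orbit \emph{without creating any other visit} (Proposition \ref{prop:double}).

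A doubled orbit corresponds to a triple $(\xi,z_1,z_2)$ of limit points, and an unwanted visit to a fourth limit point on which two simple root coordinates, indexed by $p$ and $q$, almost agree. We choose $z_1$ and $z_2$ using the mixing theorem of Chow--Sarkar \cite{CS23}, so that the two coordinates have different orders of magnitude at all but boundedly many scales. We then choose $\xi$ at random, with respect to the conformal measure of the simple root $\alpha_p$ of largest critical exponent. At a typical point of this measure, $\La$ is tangent to the $\alpha_p$-direction. This makes each unwanted visit unlikely, and strict convexity of critical exponents shows that the total probability tends to zero. The use of strict convexity to detect singular behavior of boundary maps goes back to Bishop--Steger \cite{BS93} and Burger \cite{Bur93}.

For Theorem \ref{thm:Dani}, we observe that the return times of a recurrent unipotent orbit converge to a single flag. Hyperconvexity then forces this flag to be $P$. For Theorem \ref{thm:SL7}, we embed a non-horospherical action for $\SL(2,\R)^3$ into a horospherical action for $\SL(7,\R)$.

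\subsection{Organization}
Section \ref{sec:prelim} introduces coordinates on limit sets. Theorem \ref{thm:Dani} is proved in Section \ref{sec:rigid}. Section \ref{sec:flat} contains the estimates for the random choice of $\xi$, and Section \ref{sec:exotic} the construction of exotic measures. Theorems \ref{thm:Hitchin}, \ref{thm:product} and \ref{thm:SL7} are deduced in Section \ref{sec:apps}. One derivative computation is postponed to Appendix \ref{app}.

\subsection{Notation}
We write $f\ll g$ or $f=O(g)$ if $|f|\le Cg$ for a constant $C$, and $f\asymp g$ if $f\ll g\ll f$.

\section{Basic geometry of limit sets}\label{sec:prelim}

\subsection{Flags}
Let $\alpha_1,\dots,\alpha_r$ be the simple roots. We identify $\fa$ with $\R^r$ by $b\mapsto(\alpha_i(b))_i$, so that $\fa^+=[0,\infty)^r$, and use the supremum norm. We write $a_b:=\exp b$, and $\kappa=(\kappa_1,\dots,\kappa_r)$ for the Cartan projection. The Lie algebra of $N$ is the sum of the positive root spaces, and $P^-=MAN^-$ is the opposite parabolic subgroup.

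Fix an $M$-invariant inner product on $\fg$ for which the root space decomposition is orthogonal. It gives left-invariant metrics on $G$, $N$ and $P^-$. The $\eps$-balls $N_\eps\subset N$ and $P^-_\eps\subset P^-$ around $\id$ satisfy
\begin{equation}\label{eq:contract}
a_{-b}N_\eps a_b\subset N_{\eps\exp(-\min_ib_i)}\quad\text{and}\quad a_bP^-_\eps a_{-b}\subset P^-_\eps\qquad\text{for }b\in\fa^+.
\end{equation}

For $g\in G$, set $g^+:=gP$ and $g^-:=gw_0P$. Two flags are \emph{transverse} if they equal $g^+$ and $g^-$ for some $g$. A sequence in $G$ with Cartan decompositions $g_k=l_ka_{\kappa(g_k)}l_k'$ \emph{converges to} $\xi\in\F$ if $\min_i\kappa_i(g_k)\to\infty$ and $l_kP\to\xi$. In that case $g_k'g_kg_k''$ converges to $g\xi$ whenever $g_k'\to g$ in $G$ and $g_k''$ is bounded.

\subsection{Anosov subgroups}
From now on, $\Ga<G$ is Zariski dense and Anosov. We use the following standard facts (\cite{Ben97}, \cite{GW12}, \cite{KLP17}).
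\begin{itemize}
\item Every sequence of distinct elements of $\Ga$ has a subsequence converging to a point of $\La$, and distinct points of $\La$ are transverse.
\item The set $\La$ is perfect and $\Ga$-minimal, and $\Ga$ acts cocompactly on triples of distinct points of $\La$.
\item The group $\Ga$ has no non-trivial unipotent element. The cone $\cL_\Ga$ is the asymptotic cone of $\kappa(\Ga)$. It is convex, has non-empty interior, and lies in $\inte\fa^+\cup\{0\}$.
\end{itemize}

Set $\Om:=\{g\in G:g^+,g^-\in\La\}$. A subset of $\Om$ is \emph{$\Ga$-bounded} if its image in $\Ga\ba G$ is relatively compact. For $g\in G$ with $g^+\in\La$, set
$$
\La_g:=\{n\in N:(gn)^-\in\La\}.
$$
The map $n\mapsto(gn)^-$ identifies $\La_g$ with $\La\sm\{g^+\}$. For $\ga\in\Ga$, $n\in N$ and $\ell\in MA$, we have $\La_{\ga g}=\La_g$, $\La_{gn}=n^{-1}\La_g$ and $\La_{g\ell}=\ell^{-1}\La_g\ell$.

Fix two distinct points $o_1,o_2\in\La$. Each point of $\La$ is uniformly far from one of them, and hence uniformly transverse to it. So for each compact $Q\subset G$ there is a compact $B_Q\subset N$ such that
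\begin{equation}\label{eq:BQ}
g\in Q,\ g^+\in\La\quad\Longrightarrow\quad(gn)^-\in\{o_1,o_2\}\ \text{ for some }n\in B_Q.
\end{equation}

\subsection{Hyperconvexity}
Let $N_{(i)}\triangleleft N$ be the subgroup whose Lie algebra is the sum of the positive root spaces other than $\fg_{\alpha_i}$ and $\fg_{2\alpha_i}$. For $n=\exp\sum_\alpha X_\alpha\in N$, set
$$
|n|_i:=\norm{X_{\alpha_i}}+\norm{X_{2\alpha_i}}^{1/2}.
$$
This function descends to $N/N_{(i)}$, where it vanishes only at the identity.

\begin{definition}\label{def:hyper}
We call $\Ga$ \emph{hyperconvex} if $|n|_i\neq0$ for all $g\in\Om$, all $n\in\La_g\sm\{\id\}$ and all $i$.
\end{definition}

This is a version, for all simple roots, of conditions studied by Labourie \cite{Lab06} and Pozzetti--Sambarino--Wienhard \cite{PSW21}.

\begin{example}\label{ex:hyper}
If $G$ is a product of rank-one groups, the condition says that $g^-$ and $(gn)^-$ are transverse, so it always holds. Now let $\Ga<\PSL(d,\R)$ be Hitchin. Triples in $\La$ are positive \cite[Theorem 1.15]{FG06}. That is, each $n\in\La_g\sm\{\id\}$ with $g\in\Om$ is conjugate by a diagonal matrix to a totally positive unipotent matrix. In particular,
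\begin{equation}\label{eq:positive}
n_{i,i+1}\ne0\qquad\text{and}\qquad0<\frac{n_{i,i+2}}{n_{i,i+1}\,n_{i+1,i+2}}<1
\end{equation}
whenever these entries are defined, and $\Ga$ is hyperconvex.
\end{example}

For the remainder of this section, $\Ga$ is hyperconvex. For $g\in\Om$ and $n\in\La_g\sm\{\id\}$, define the \emph{scale} of $n$ by
$$
b(n)=(b_1(n),\dots,b_r(n)):=(\log|n|_1,\dots,\log|n|_r)\in\fa.
$$
Then $b(a_{-c}na_c)=b(n)-c$. We call the pair $(g,n)$ \emph{normalized} if $b(n)=0$. Through $(g,n)\mapsto(g^+,g^-,(gn)^-)$, normalized pairs form a principal $M$-bundle over the triples of distinct limit points. Hence they form a compact set modulo $\Ga$. In particular their second entries lie in a compact subset of $N$, and the set $\cT\subset\Om$ of their first entries is $\Ga$-bounded. Note that
\begin{equation}\label{eq:T}
ga_{b(n)}\in\cT\qquad\text{for all }g\in\Om\text{ and }n\in\La_g\sm\{\id\}.
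\end{equation}

\begin{lemma}\label{lem:scale}
Let $\cK\subset\Om$ be $\Ga$-bounded. Uniformly over $g\in\cK$ and $n\in\La_g\sm\{\id\}$, the following hold.
\begin{enumerate}
\item As $n\to\infty$, every coordinate of $b(n)$ tends to $+\infty$.
\item An upper bound on one coordinate of $b(n)$ bounds $n$, and bounds all coordinates from above. A lower bound on one coordinate bounds all coordinates from below.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue with sequences $g_k\to g\in\Om$ and $n_k\in\La_{g_k}\sm\{\id\}$, and pass to subsequences freely. Put $c_k:=b(n_k)$.

Suppose that $n_k\to\infty$. As $a_{-c_k}n_ka_{c_k}$ is bounded, $c_k\to\infty$. We may assume that all $c_k$ lie in $w\fa^+$ for one Weyl element $w$. By Equation \eqref{eq:T}, $g_ka_{c_k}$ is at bounded distance from some $\ga_k\in\Ga$. Hence all coordinates of $w^{-1}c_k$ tend to $+\infty$, and $\ga_k$ converges to $gwP\in\La$. This flag is equal or transverse to $gP\in\La$, so $w\in\{\id,w_0\}$. If $w=w_0$, then $n_k$ is bounded by Equation \eqref{eq:contract}. Thus $w=\id$, which proves (1).

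If $n_k\to\id$, all coordinates of $c_k$ tend to $-\infty$. If $n_k\to n\ne\id$, then $n\in\La_g$, and $c_k\to b(n)\in\fa$ by hyperconvexity. These three cases together give (2).
\end{proof}

\begin{lemma}\label{lem:proper}
Each $N_{(i)}$ acts properly on $\E_\Ga$.
\end{lemma}

\begin{proof}
Let $Q\subset G$ be compact. Suppose that $g\in Q$, $g^+\in\La$, $u\in N_{(i)}$ and $gu\in\Ga Q$. By Equation \eqref{eq:BQ} there are $n,n'\in B_Q$ with $gn,gun'\in\Om$. Then $n^{-1}un'\in\La_{gn}$, and $|n^{-1}un'|_i=|n^{-1}n'|_i$ is bounded. By Lemma \ref{lem:scale}, $u$ is bounded in terms of $Q$.
\end{proof}

\begin{lemma}\label{lem:ladder}
Let $\cK\subset\Om$ be $\Ga$-bounded. There is a compact $D\subset[1,\infty)^r$ such that each $g\in\cK$ admits a sequence $0=b^0,b^1,b^2,\dots$ in $\fa$ with
$$
b^j-b^{j-1}\in D\quad\text{and}\quad ga_{b^j}\in\cT\qquad\text{for all }j\ge1.
$$
\end{lemma}

We call such a sequence a \emph{ladder} for $g$. By the definition of $\cT$, each $b^j$ with $j\ge1$ is the scale of an element of $\La_g$.

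\begin{proof}
We may assume that $\cK\supset\cT$ is $\Ga$-invariant with compact quotient. Since $\La$ is perfect, $\La_g$ is unbounded. So it contains some $n$ with $b(n)\in(1,\infty)^r$, by Lemma \ref{lem:scale}. If the flag $(gn)^-$ is kept fixed, $n$ varies continuously with $g$. By compactness, $b(n)$ can be chosen in a compact set $D$ independent of $g\in\cK$. Now use Equation \eqref{eq:T} and iterate.
\end{proof}

\section{Rigidity of horospherical invariant measures}\label{sec:rigid}

This section shows that, for hyperconvex groups, all non-trivial unipotent dynamics takes place on $\E_\Ga$.

\begin{theorem}\label{thm:reduction}
Let $\Ga<G$ be a Zariski dense hyperconvex Anosov subgroup and let $U<N$ be a connected subgroup. Let $\mu$ be a $U$-invariant ergodic Radon measure on $\Ga\ba G$ which is not supported on a closed $U$-orbit. Then $\mu$ is supported on $\E_\Ga$, and $U$ is contained in none of the $N_{(i)}$.
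\end{theorem}

The unipotent radical of a parabolic subgroup strictly containing $P$ lies in some $N_{(i)}$. So Theorem \ref{thm:Dani} follows from Theorems \ref{thm:reduction} and \ref{thm:CK}.

\subsection{The flag of a recurrent point}
A \emph{return sequence} for $x\in\Ga\ba G$ is a sequence $u_k\to\infty$ in $U$ with $xu_k\to x$. We call $x$ \emph{recurrent} if it has one. The next lemma does not use hyperconvexity.

\begin{lemma}\label{lem:oneend}
All return sequences for a recurrent point $x$ converge to one flag $\eta(x)\in\F$. The map $\eta$ is Borel, and $\eta(xu)=u^{-1}\eta(x)$ for $u\in U$. If $x=[g]$, then $g\eta(x)\in\La$.
\end{lemma}

\begin{proof}
Let $V:=\bigwedge^{\dim N}\fg$. Its highest weight space $V^+=\bigwedge^{\dim N}\Lie N$ is a line. Let $V^-$ be the sum of the other weight spaces. We attach to flags the lines $L(g^+):=gV^+$ and the hyperplanes $H(g^-):=gV^-$. By the Bruhat decomposition, $L(\xi)\not\subset H(\zeta)$ if and only if $\xi$ and $\zeta$ are transverse.

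Let $u_k$ be a return sequence for $x=[g]$, and write $gu_k=\ga_kg_k$ with $\ga_k\in\Ga$ and $g_k\to g$. Along a subsequence, $\ga_k\to\xi\in\La$ and $\ga_k^{-1}\to\zeta\in\La$. By the Cartan decomposition, we may also assume that $\ga_k/\norm{\ga_k}$ converges in $\operatorname{End}(V)$ to an operator $\Pi$ with image $L(\xi)$ and kernel $H(\zeta)$. Then $u_k/\norm{\ga_k}\to g^{-1}\Pi g$. Since $\tr u_k=\dim V$, we get $\tr\Pi=0$. So $\xi$ and $\zeta$ are not transverse, and hence $\xi=\zeta$.

Let $u_k'$, $\xi'$, $\Pi'$ come from a subsequence of any other return sequence. As $u_ku_k'\in U$ is unipotent, the same argument gives $\tr(\Pi\Pi')=0$. Thus $L(\xi')\subset H(\xi)$ or $L(\xi)\subset H(\xi')$, and so $\xi=\xi'$. Therefore all return sequences converge to $\eta(x):=g^{-1}\xi$.

Equivariance holds because $u^{-1}u_ku$ is a return sequence for $xu$. The graph of $\eta$ consists of the pairs $(x,\eta)$ such that some return sequence for $x$ converges to $\eta$. This is a $G_\delta$ set, so $\eta$ and its domain are Borel by the Lusin--Souslin theorem.
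\end{proof}

\begin{lemma}\label{lem:uniqueflag}
A subgroup of $N$ contained in none of the $N_{(i)}$ fixes no flag other than $P$.
\end{lemma}

\begin{proof}
Any other flag is $nwP$ with $n\in N$ and $w\ne\id$. Choose $i$ with $w^{-1}\alpha_i<0$. The stabilizer of $nwP$ in $N$ is $n(N\cap wNw^{-1})n^{-1}\subset N_{(i)}$.
\end{proof}

\subsection{Proof of the rigidity}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
By ergodicity, almost every orbit is dense in $\supp\mu$. Suppose that a point $x$ with dense orbit is not recurrent. Then $xU\cap O\subset xB$ for an open $O\ni x$ and a compact $B\subset U$. Hence $O\cap\supp\mu\subset xB$, and $xU$ is conull. So $\mu$ corresponds to the counting measure on a $\Ga$-orbit in $G/U$. This orbit is closed because $\mu$ is Radon, contrary to our hypothesis. Thus $\mu$-almost every point is recurrent.

The $U$-orbits in $\F$ are locally closed, so countably many invariant Borel sets separate them. By ergodicity, $\eta$ takes almost all of its values in one orbit $U\eta_0$. Let $U_0$ be the stabilizer of $\eta_0$ in $U$, and write $\eta_0=g_0P$. The unipotent group $g_0^{-1}U_0g_0$ lies in $P$, and hence in $N$.

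\begin{claim*}
The group $g_0^{-1}U_0g_0$ is contained in none of the $N_{(i)}$.
\end{claim*}

Suppose otherwise. By Lemma \ref{lem:proper}, $U_0$ acts properly on $\E_\Ga g_0^{-1}$, so the quotient $\E_\Ga g_0^{-1}/U_0$ is Hausdorff and second countable. Choose a Borel map $s:U\eta_0\to U$ with $s(\eta)\eta_0=\eta$. The point $x\,s(\eta(x))$ has flag $\eta_0$, so it lies in $\E_\Ga g_0^{-1}$ by Lemma \ref{lem:oneend}. Its class modulo $U_0$ is a $U$-invariant Borel function of $x$, and hence is almost everywhere constant. Then a single $U$-orbit is conull, which we excluded above. The claim follows.

By Lemma \ref{lem:uniqueflag}, $\eta_0$ is the only flag fixed by $U_0$. So the normalizer of $U_0$ in $U$ fixes $\eta_0$, and hence equals $U_0$. As $U$ is nilpotent, $U_0=U$. Since $U$ fixes $P$, we get $\eta_0=P$, and we may take $g_0=\id$. Thus $\eta=P$ almost everywhere, which implies that $\mu$ is supported on $\E_\Ga$. The last assertion is the claim.
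\end{proof}

\section{Flat limit points}\label{sec:flat}

In this section and the next, $\Ga<G$ is Zariski dense and belongs to one of two families.
\begin{itemize}
\item[(P)] $G$ is locally isomorphic to $\prod_{i=1}^r\SO(d_i,1)$ with $r\ge2$ and $d_i\ge2$, and $\Ga$ is Anosov.
\item[(H)] $G=\PSL(d,\R)$ with $d\ge3$, and $\Ga$ is Hitchin.
\end{itemize}
In both cases $\Ga$ is hyperconvex and no $2\alpha_i$ is a root. Taking the $\fg_{\alpha_i}$-component of $\log n$ defines a homomorphism $\pi_i:N\to\fg_{\alpha_i}$, and $|n|_i=\norm{\pi_i(n)}$. Put $\pi:=(\pi_1,\dots,\pi_r)$. The group $MA$ acts on each $\fg_{\alpha_i}$ by similarities. The $MA$-orbit of $\pi(n)$ is open in $\bigoplus_i\fg_{\alpha_i}$ whenever all $\pi_i(n)$ are non-zero.

\subsection{Admissible subgroups}
For a linear form $\psi$ which is positive on $\cL_\Ga\sm\{0\}$, let $\delta_\psi\in(0,\infty)$ be the critical exponent of $\sum_{\ga\in\Ga}e^{-s\psi(\kappa(\ga))}$. Write $\delta_i:=\delta_{\alpha_i}$.

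\begin{definition}\label{def:admissible}
A subgroup $U<N$ is \emph{admissible} if it is the preimage under $\pi$ of a linear subspace, and the following hold.
\begin{itemize}
\item[(U1)] There are $h\in\Om$ and $u_*\in U\cap\La_h$ with $u_*\ne\id$.
\item[(U2)] There is $v\in\inte\cL_\Ga$ such that $\exp(\R v)$ normalizes $U$.
\item[(U3)] There are $p\ne q$ such that $\delta_p=\max_i\delta_i$ and $(\pi_p,\pi_q)(U)$ is a line.
\end{itemize}
\end{definition}

Fix an admissible $U$, and put $\delta:=\delta_p$. After conjugating $U$ by an element of $A$, which affects none of our conclusions, we may assume that $b(u_*)=0$. The line in (U3) is then spanned by the pair of unit vectors $(X_p,X_q):=(\pi_p(u_*),\pi_q(u_*))$. It follows that $v_p=v_q$, and we normalize $v_p=v_q=1$. Set
$$
\chi(n):=\min_{t\in\R}\big(\norm{\pi_p(n)-tX_p}+\norm{\pi_q(n)-tX_q}\big).
$$
For $u\in U$, $n\in N$ and $t\in\R$, we have
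\begin{equation}\label{eq:chi}
\chi(un)=\chi(n),\qquad\chi(a_{-tv}na_{tv})=e^{-t}\chi(n),\qquad\chi(n)\ge|n|_q-|n|_p.
\end{equation}

\subsection{Patterson--Sullivan theory}
Let $\sigma:G\times\F\to\fa$ be the Iwasawa cocycle. We use two known results on Zariski dense Anosov subgroups.

\begin{theorem}\label{thm:PS}
Let $\psi$ and $\psi'$ be linear forms which are positive on $\cL_\Ga\sm\{0\}$.
\begin{enumerate}
\item \textup{(\cite{Qui02}, \cite{CZZ24})} There is a probability measure $\nu$ on $\La$ with $\frac{d\ga_*\nu}{d\nu}(\xi)=e^{-\delta_\psi\psi(\sigma(\ga^{-1},\xi))}$ for all $\ga\in\Ga$.
\item \textup{(\cite[Proposition 4.11]{PS17}; see also \cite{CZZ24})} If $\psi\ne\psi'$ and $\delta_\psi=\delta_{\psi'}=1$, then $\delta_{(\psi+\psi')/2}<1$.
\end{enumerate}
\end{theorem}

Let $\nu$ be the measure in (1) for $\psi=\alpha_p$. Its support is $\La$, by minimality. Applying (2) to $\delta_p\alpha_p$ and $\delta_i\alpha_i$, and using $\delta_i\le\delta$, we obtain
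\begin{equation}\label{eq:sum}
\sum_{\ga\in\Ga}e^{-\delta(\kappa_p(\ga)+\kappa_i(\ga))/2}<\infty\qquad\text{for every }i\ne p.
\end{equation}

For $g\in\Om$ and $n\in\La_g\sm\{\id\}$, the flag $(gn)^-$ is transverse to $g^-$. So there is a unique $Y(n)\in\Lie N^-$ with
$$
(gn)^-=(g\exp Y(n))^+.
$$
It depends only on $n$, and $Y(a_cna_{-c})=\Ad(a_c)Y(n)$. Let $Y_p(n)$ be its component in $\fg_{-\alpha_p}$. This component is non-zero, by hyperconvexity applied to $w_0^{-1}\exp(Y(n))w_0\in\La_{gw_0}$. By compactness, $\norm{Y_p(n)}\asymp\norm{Y(n)}\asymp1$ on normalized pairs. Every positive root other than $\alpha_p$ involves some $\alpha_i$ with $i\ne p$. Conjugating by $a_{b(n)}$ therefore gives
\begin{equation}\label{eq:Y}
\norm{Y_p(n)}\asymp e^{-b_p(n)},\qquad\norm{Y(n)-Y_p(n)}\ll\max_{i\ne p}e^{-b_i(n)}\qquad\text{if }b(n)\in\fa^+.
\end{equation}
In the same way, $Y(n)$ is bounded whenever the coordinates of $b(n)$ are bounded from below.

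\begin{definition}
A point $\xi\in\La$ is \emph{flat} if, for $g\in\Om$ with $g^+=\xi$,
$$
\min_{i\ne p}b_i(n)-b_p(n)\to+\infty\qquad\text{as }n\to\infty\text{ in }\La_g.
$$
A set $E\subset\La$ is \emph{uniformly flat} if the convergence is uniform over all $g$ with $g^+\in E$ in any given compact subset of $\Om$.
\end{definition}

Two choices of $g$ in a compact set differ by a bounded element of $P$. By Lemma \ref{lem:scale}(1), this changes the scales of large elements by a bounded amount. So flatness does not depend on $g$, and it is $\Ga$-invariant. By Equation \eqref{eq:Y}, $\La$ is tangent to the direction $\fg_{-\alpha_p}$ at a flat point.

\begin{lemma}\label{lem:flat}
\begin{enumerate}
\item For $g$ in a compact subset of $\Om$ and $t\ge0$,
$$
\nu\big(\{g^+\}\cup\{(gn)^-:n\in\La_g\sm\{\id\},\ b_p(n)\ge t\}\big)\ll e^{-\delta t}.
$$
In particular, $\nu$ has no atoms.
\item $\nu$-almost every point is flat. Every Borel set of positive measure contains a uniformly flat Borel set of positive measure.
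\end{enumerate}
\end{lemma}

\begin{proof}
For a compact $Q\subset G$ and $\ga\in\Ga$, consider the shadow
$$
S_Q(\ga):=\{g^+:g\in Q\text{ and }ga_b\in\ga Q\text{ for some }b\in\fa^+\}.
$$
For such $g$ and $b$, we have $b=\kappa(\ga)+O(1)$ and $\sigma(\ga^{-1},g^+)=-b+O(1)$. Since $\ga_*\nu(S_Q(\ga))\le1$, conformality gives
\begin{equation}\label{eq:shadow}
\nu(S_Q(\ga))\ll e^{-\delta\kappa_p(\ga)},
\end{equation}
with a constant depending on $Q$.

(1) Take a ladder for $g$, and $j$ with $b^j_p\le t<b^{j+1}_p$. Choose $\ga\in\Ga$ at bounded distance from $ga_{b^j}$, so that $\kappa_p(\ga)=t+O(1)$. If $b_p(n)\ge t$, then Lemma \ref{lem:scale}, applied at $ga_{b^j}$, bounds all coordinates of $b(n)-b^j$ from below. So $Y(n)$ and $\Ad(a_{-b^j})Y(n)$ are bounded. Hence $g\exp Y(n)$ is bounded, and $g\exp(Y(n))a_{b^j}$ is at bounded distance from $\ga$. The set in question thus lies in $S_Q(\ga)$ for a fixed $Q$, and Equation \eqref{eq:shadow} applies.

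(2) Choose a compact $Q\subset\Om$ with $\cT\subset\Ga Q$ and $\{g^+:g\in Q\}=\La$. Suppose that $\xi$ is not flat. By Equation \eqref{eq:T} and Lemma \ref{lem:scale}(1), there are $i\ne p$ and an integer $C$ such that $\xi\in S_Q(\ga)$ for infinitely many $\ga$ with $\kappa_i(\ga)\le\kappa_p(\ga)+C$. For fixed $i$ and $C$, the measures of these shadows are summable by Equations \eqref{eq:sum} and \eqref{eq:shadow}. The Borel--Cantelli lemma gives the first assertion. The second follows from Egorov's theorem, applied to the Borel functions
$$
\xi\mapsto\inf\{b_i(n)-b_p(n):i\ne p,\ g\in Q,\ g^+=\xi,\ n\in\La_g\sm N_m\},\qquad m\ge1.\qedhere
$$
\end{proof}

\subsection{Transversality}
For $n_2,n_3\in N$ with $\pi_q(n_2)\ne0$, set
$$
F(n_2,n_3):=\pi_p(n_3)-\frac{\langle\pi_q(n_3),\pi_q(n_2)\rangle}{\norm{\pi_q(n_2)}^2}\,\pi_p(n_2)\in\fg_{\alpha_p}.
$$
This map is equivariant under conjugation by $MA$. If $\pi(n_2)=\pi(u_*)$, then $\norm{F(n_2,n_3)}\le\chi(n_3)$.

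For $n\in N$ and small $Y\in\Lie N^-$, define $n^Y\in N$ by $\exp(-Y)n\in n^YP^-$. Thus $(gn)^-=(g\exp(Y)n^Y)^-$ for every $g\in G$. The following is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:derivative}
Let $g\in\Om$, and let $\id,n_2,n_3\in\La_g$ be distinct, with $\pi(n_2)=\pi(u_*)$ and $\chi(n_3)=0$. Then the differential of $Y\mapsto F(n_2^Y,n_3^Y)$ at $0$ is injective on $\fg_{-\alpha_p}$.
\end{lemma}

For $C,t>0$ and distinct $z_1,z_2,z_3\in\La$, let $\Bad_C(z_1,z_2,z_3;t)$ be the set of $\xi\in\La$ for which there are $g\in\Om$ and $n_2,n_3\in\La_g$ with
$$
(g^+,g^-,(gn_2)^-,(gn_3)^-)=(\xi,z_1,z_2,z_3),\qquad\chi(n_3)\le t,
$$
and
\begin{equation}\label{eq:config}
d(g,h)\le1,\quad\pi(n_2)=\pi(u_*),\quad\norm{b(n_3)}\le C,\quad\norm{b(n_2^{-1}n_3)}\le C.
\end{equation}

\begin{proposition}\label{prop:bad}
Let $E\subset\La$ be a uniformly flat Borel set and let $C>0$. Then
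$$
\nu\big(E\cap\Bad_C(z_1,z_2,z_3;t)\big)\ll t^\delta,
$$
with a constant independent of $z_1,z_2,z_3$ and $t$.
\end{proposition}

\begin{proof}
We may assume that $t$ is small. By Lemma \ref{lem:scale}, the triples $(g,n_2,n_3)$ satisfying Equation \eqref{eq:config} form a compact set. So the functions $\Phi(Y):=F(n_2^Y,n_3^Y)$ are uniformly $C^2$ on a fixed neighborhood of $0$. By Lemma \ref{lem:derivative} and compactness, $\norm{D_0\Phi(Y)}\gg\norm Y$ for $Y\in\fg_{-\alpha_p}$, as soon as $\chi(n_3)$ is small enough.

Let $\xi\ne\xi'$ be points of $E\cap\Bad_C(z_1,z_2,z_3;t)$, with data $(g,n_2,n_3)$ and $(g',n_2',n_3')$. Write $\xi'=(gn)^-$ with $n\in\La_g$. As $d(\xi,\xi')\to0$, we have $n\to\infty$ uniformly. Then $Y(n)\to0$ and $\norm{Y(n)-Y_p(n)}/\norm{Y_p(n)}\to0$ uniformly, by Equation \eqref{eq:Y} and uniform flatness. Taylor's formula gives $\eps_0>0$, depending only on $E$ and $C$, such that
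$$
\norm{\Phi(Y(n))-\Phi(0)}\gg e^{-b_p(n)}\qquad\text{if }d(\xi,\xi')\le\eps_0.
$$

On the other hand, $g'$ and $g\exp Y(n)$ determine the same pair of flags $(\xi',z_1)$. So they differ by a bounded element of $MA$, which conjugates $(n_2^{Y(n)},n_3^{Y(n)})$ to $(n_2',n_3')$. Hence both $\Phi(0)$ and $\Phi(Y(n))$ are $O(t)$, and $b_p(n)\ge\log(1/t)-O(1)$.

By Lemma \ref{lem:flat}(1), the part of our set within distance $\eps_0$ of $\xi$ has measure $O(t^\delta)$. To finish, cover $\La$ by finitely many sets of diameter at most $\eps_0$.
\end{proof}

\section{Existence of exotic invariant Radon measures}\label{sec:exotic}

With the notation of Section \ref{sec:flat}, we now prove the main existence result.

\begin{theorem}\label{thm:exotic}
Let $\Ga<G$ be Zariski dense and of type \textup{(P)} or \textup{(H)}, and let $U<N$ be admissible. Then $U$ has uncountably many exotic measures on $\E_\Ga$, up to scaling and translation by the normalizer of $U$.
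\end{theorem}

\subsection{Connecting orbits}
The set $\E_\Ga$ is a finite disjoint union of $P^\circ$-minimal sets (see \cite{LO24a}). Let $\Om_0$ consist of those $g\in\Om$ for which $[g]$ lies in the same one as $[h]$. Then $\Om_0$ is open and closed in $\Om$, and $\Om\cap\Ga\Om_0AN=\Om_0$. Put $\cT_0:=\cT\cap\Om_0$, and note that $h,hu_*\in\cT_0$. We use the following consequence of local mixing.

\begin{theorem}[{\cite[Theorem 1.2]{CS23}}]\label{thm:mixing}
Let $v\in\inte\cL_\Ga$, and let $O,O'\subset G$ be open sets meeting $\Om_0$. Then $Oa_{-tv}\cap\Ga O'\ne\emptyset$ for all large $t$.
\end{theorem}

\begin{lemma}\label{lem:connect}
For each $0<\eps<1$ there is $T\ge2/\min_iv_i$ with the following property. Let $g,g'\in\cT_0$, and let $c^1,\dots,c^k\in\fa$ satisfy $\norm{c^j-Tv}\le1$. Then there is $f\in N_{2\eps}\cap\La_g$ such that
$$
gfa_{-(c^1+\dots+c^k)}\in\Ga g'P^-_\eps\quad\text{and}\quad gfa_{-(c^1+\dots+c^j)}\in\cT P^-_1N_2\quad\text{for }1\le j\le k.
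$$
\end{lemma}

\begin{proof}
Let $\cK:=\Om_0\cap\cT_0P^-_1$. We first show that, for large $T$,
\begin{equation}\label{eq:step}
g,g'\in\cK,\ \norm{c-Tv}\le1\quad\Longrightarrow\quad gna_{-c}\in\Ga g'P^-_\eps\ \text{ for some }n\in N_\eps.
\end{equation}
Let $\eps'>0$. The points $g$ and $g'a_{c-Tv}$ range over a $\Ga$-bounded subset of $\Om_0$. Cover it modulo $\Ga$ by finitely many small balls, and apply Theorem \ref{thm:mixing} to each pair of them. For all large $T$, we obtain $n_1\in N_{\eps'}$ and $s_1\in P^-_{\eps'}$ such that $gn_1s_1a_{-c}$ is $\eps'$-close to $\Ga g'$. By Equation \eqref{eq:contract}, $gn_1a_{-c}$ is $2\eps'$-close to $\Ga g'$. So it equals $\ga g'sn_2$, where $\ga\in\Ga$, and $s\in P^-$ and $n_2\in N$ have size $O(\eps')$. For small $\eps'$, the element $n:=n_1a_{-c}n_2^{-1}a_c$ satisfies Equation \eqref{eq:step}.

Now let $g,g'\in\cT_0$. Put $g_0:=g$, and inductively choose $n_j\in N_\eps$ with
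$$
g_j:=g_{j-1}n_ja_{-c^j}\in\Ga g'P^-_\eps.
$$
The induction continues because $g_j^-\in\La$ and $g_j\in g_{j-1}AN$, so that $g_j\in\cK$. Moving the elements of $A$ to the right, we get $g_k=gfa_{-(c^1+\dots+c^k)}$ with $f\in\La_g$. All $c^j$ lie in $[1,\infty)^r$, so $f\in N_{2\eps}$ by Equation \eqref{eq:contract}. For the same reason, $gfa_{-(c^1+\dots+c^j)}\in g_jN_{2\eps}$.
\end{proof}

\subsection{Doubling an orbit}
Fix any $\Ga$-invariant $\nu$-conull Borel set $\La'\subset\La$ of flat points, and put
$$
\cG:=\{g\in\Om_0:g^+\in\La'\}.
$$

We first describe visits to a compact set $Q\subset G$. Let $R:=1+\max_{B_Q}\chi$. Suppose that $y\in\Om$, $u'\in U$ and $yu'\in\ga Q$ with $\ga\in\Ga$. By Equations \eqref{eq:BQ} and \eqref{eq:chi}, there is
\begin{equation}\label{eq:visit}
n\in\La_y\cap u'B_Q\qquad\text{with}\qquad\chi(n)\le R\quad\text{and}\quad(yn)^-\in\{\ga o_1,\ga o_2\}.
\end{equation}
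Put $\tau(b):=b_q-b_p$ for $b\in\fa$, so that $\tau(v)=0$. By Equation \eqref{eq:chi},
\begin{equation}\label{eq:tilt}
\chi(n)\le R\ \text{ and }\ b_p(n)\ge\log R\quad\Longrightarrow\quad\tau(b(n))\le1.
\end{equation}
If $y\in\cG$, then flatness and Equation \eqref{eq:tilt} bound $n$. So $\{u'\in U:yu'\in\Ga Q\}$ is bounded, and the orbit $[y]U$ is closed.

In the next proposition it is essential that $B$ does not depend on $O$.

\begin{proposition}\label{prop:double}
Let $x\in\cG$ and let $Q\subset G$ be compact. There is a compact $B\subset U$ with the following property. For each neighborhood $O$ of $x$ in $G$, there are $y\in O\cap\cG$, $u\in U$ and $\ga\in\Ga\sm\{\id\}$ such that $\ga yu\in O$ and
$$
\{u'\in U:yu'\in\Ga Q\}\subset B\cup uB.
$$
\end{proposition}

\begin{proof}
Fix a ladder $b^0,b^1,\dots$ for $x$. Since $x^+$ is flat, $\tau(b^j)\to+\infty$. Let $O$ be given; we may assume that it is bounded. Choose $0<\eps_1<1$ with $xP^-_{2\eps_1}\subset O$. Put $h_1:=h$ and $h_2:=hu_*$. The index $\iota$ below ranges over $\{1,2\}$.

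\medskip
\noindent{\bf Step 1.} \emph{Frames for nearby triples.} There is $0<\eps<\eps_1$ with the following property. Let $f_\iota\in N_{2\eps}\cap\La_{h_\iota}$, and let $\xi\in\La$ with $d(\xi,h^+)<\eps$. Then there are $g_\iota\in\Om_0\cap h_\iota f_\iota P^-_{\eps_1}$ and $\bar u\in N$ with
\begin{equation}\label{eq:frames}
g_1^+=\xi,\qquad d(g_1,h)\le1,\qquad g_2=g_1\bar u,\qquad\pi(\bar u)=\pi(u_*).
\end{equation}
In particular, $\bar u\in U$.

Indeed, take $g\in h_1f_1N^-$ with $g^+=\xi$, and $n\in N$ with $(gn)^-=(h_2f_2)^-$. As $\eps\to0$, we have $g\to h$ and $n\to u_*$. Since the $MA$-orbit of $\pi(u_*)$ is open, there is $\ell\in MA$ close to $\id$ with $\pi(\ell^{-1}n\ell)=\pi(u_*)$. Put $g_1:=g\ell$ and $\bar u:=\ell^{-1}n\ell$. Then $g_\iota$ is close to $h_\iota f_\iota$ and $g_\iota^-=(h_\iota f_\iota)^-$, as required.

By Lemma \ref{lem:flat}, we can fix a uniformly flat Borel set $E\subset\La'$ in the $\eps$-ball around $h^+$ with $\nu(E)>0$. Let $T$ be given by Lemma \ref{lem:connect} for this $\eps$.

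\medskip
\noindent{\bf Step 2.} \emph{A family of doubled orbits.} Let $J$ be a large integer, to be fixed in Step 3, and fix an integer $m\ge\norm{b^J}$. For $k>m$, set
$$
c^j:=Tv-b^J/m\quad(1\le j\le m),\qquad c^j:=Tv\quad(m<j\le k).
$$
The sum of these vectors is $kTv-b^J$. Lemma \ref{lem:connect} with $g=h_\iota$ and $g'=xa_{b^J}$ gives $f_\iota\in N_{2\eps}\cap\La_{h_\iota}$. Put $z_\iota:=(h_\iota f_\iota)^-$.

For each $\xi\in E$, take $g_1,g_2,\bar u$ from Step 1. The flags $g_\iota^-=z_\iota$ depend on $k$, but not on $\xi$. Define
$$
y_\iota:=g_\iota a_{-kTv}\in\cG\qquad\text{and}\qquad u:=a_{kTv}\bar ua_{-kTv}\in U,
$$
so that $y_2=y_1u$. Lemma \ref{lem:connect} and Equation \eqref{eq:contract} give $y_\iota a_{b^J}\in\Ga xa_{b^J}P^-_{2\eps_1}$, and more generally
\begin{align}
y_\iota a_{b^j}&\in\Ga xa_{b^j}P^-_{2\eps_1}&&\text{for }0\le j\le J,\label{eq:low}\\
y_\iota a_{b^J+jTv}&\in\cT P^-_1N_2P^-_1&&\text{for }0\le j\le k-m.\label{eq:mid}
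\end{align}
The case $j=0$ of Equation \eqref{eq:low} shows that $y_1,y_2\in\Ga O$. Note that all the points in these two equations lie in a $\Ga$-bounded subset of $\Om$ which depends only on $x$.

\medskip
\noindent{\bf Step 3.} \emph{Excluding visits at most scales.} For $n\in\La_{y_\iota}$, write $\bar n:=a_{-kTv}na_{kTv}\in\La_{g_\iota}$.

\begin{claim*}
There is a compact $B_1\subset N$, depending only on $x$ and $Q$, with the following property. For a suitable $J$, there is $C>0$ such that for all large $k$, all $\xi\in E$, and all $n\in\La_{y_\iota}$ with $\chi(n)\le R$,
$$
n\in B_1\qquad\text{or}\qquad\norm{b(\bar n)}\le C.
$$
\end{claim*}

By Lemma \ref{lem:scale} applied at $y_\iota$, an upper bound on $|n|_p$ in terms of $x$ and $Q$ puts $n$ in such a set $B_1$. So we may assume that $b_p(n)\ge\log R\ge0$. Then $\tau(b(n))\le1$ by Equation \eqref{eq:tilt}. We distinguish three ranges.

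Suppose first that $b_p(n)\le b^J_p$. Choose $j\le J$ with $b^j_p$ closest to $b_p(n)$. By Equation \eqref{eq:low} and Lemma \ref{lem:scale}(2), $b(n)=b^j+O(1)$, with a constant depending only on $x$. Since $\tau(b^j)\to+\infty$, this bounds $j$, and hence $b_p(n)$, in terms of $x$.

Suppose next that $b^J_p\le b_p(n)\le b^J_p+(k-m)T$. By Equation \eqref{eq:mid} and Lemma \ref{lem:scale}(2), $b(n)=b^J+jTv+O(1)$ for some $j$, with a constant depending only on $x$ and $T$. Thus $\tau(b(n))=\tau(b^J)+O(1)$. Since $T$ was chosen before $J$, we can fix $J$ so large that this contradicts $\tau(b(n))\le1$.

In the remaining range, $b_p(\bar n)\ge-mT$. Also $\tau(b(\bar n))=\tau(b(n))\le1$. The frames $g_\iota$ lie in a fixed compact set and $g_\iota^+\in E$, so uniform flatness bounds $\bar n$. Now Lemma \ref{lem:scale}(2) bounds $\norm{b(\bar n)}$ independently of $k$ and $\xi$. This proves the claim.

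\medskip
\noindent{\bf Step 4.} \emph{Choosing $\xi$.} Put $B:=U\cap B_1B_Q^{-1}$. Call $\xi\in E$ \emph{$k$-bad} if $y_1u'\in\ga'Q$ for some $u'\in U\sm(B\cup uB)$ and $\ga'\in\Ga$.

Suppose that $\xi$ is $k$-bad, and take $n\in\La_{y_1}\cap u'B_Q$ as in Equation \eqref{eq:visit}. Then $u^{-1}n\in\La_{y_2}$, and $\chi(u^{-1}n)=\chi(n)\le R$. Neither $n$ nor $u^{-1}n$ lies in $B_1$. By the claim and Equation \eqref{eq:chi},
$$
\norm{b(\bar n)}\le C,\qquad\norm{b(\bar u^{-1}\bar n)}\le C,\qquad\chi(\bar n)\le Re^{-kT}.
$$
Moreover $(g_1\bar n)^-=(y_1n)^-=\ga'o_l$ for $l=1$ or $2$. Together with Equation \eqref{eq:frames}, the triple $(g_1,\bar u,\bar n)$ shows that
$$
\xi\in\Bad_C(z_1,z_2,\ga'o_l;Re^{-kT}).
$$
Finally, $g_1\bar n$ is bounded and $g_1\bar na_{-kTv}=y_1n\in\ga'QB_Q$. So the inverse of $\ga'$ belongs to
$$
\Ga_k:=\{\ga\in\Ga:\norm{\kappa(\ga)-kTv}\le C'\},
$$
where $C'$ is independent of $k$ and $\xi$. By Proposition \ref{prop:bad}, the $k$-bad points lie in a set whose measure is
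$$
\ll\#\Ga_k\cdot e^{-\delta kT}\ll\sum_{\ga\in\Ga_k}e^{-\delta(\kappa_p(\ga)+\kappa_q(\ga))/2}.
$$
By Equation \eqref{eq:sum}, this tends to $0$ as $k\to\infty$.

So for large $k$ we can choose $\xi\in E$ which is not $k$-bad. Take $\ga_\iota\in\Ga$ with $\ga_\iota y_\iota\in O$, and put $y:=\ga_1y_1$ and $\ga:=\ga_2\ga_1^{-1}$. Then $\ga yu=\ga_2y_2\in O$. As $O$ is bounded and $|u|_p=e^{kT}$, we have $\ga\ne\id$ for large $k$.
\end{proof}

\subsection{Proof of the existence}

\begin{proof}[Proof of Theorem \ref{thm:exotic}]
We work in $G/U$, on which $\Ga$ acts freely. For $z=gU$, put $z^+:=g^+$. Let $\cG_U$ be the image of $\cG$ in $G/U$. For $z\in\cG_U$ and a compact $Q\subset G/U$, the set
$$
R_Q(z):=\{\ga\in\Ga:\ga z\in Q\}
$$
is finite, by the remark following Equation \eqref{eq:tilt}.

\begin{claim*}
Let $z\in\cG_U$, let $O$ be a neighborhood of $z$, and let $Q_0,\dots,Q_k\subset G/U$ be compact. Then there are $z'\in O\cap\cG_U$ and $\ga\ne\id$ in $\Ga$ with $\ga z'\in O$ and
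$$
R_{Q_j}(z')\subset R_{Q_j}(z)\cdot\{\id,\ga\}\qquad\text{for }0\le j\le k.
$$
\end{claim*}

Write $z=xU$ with $x\in\cG$, and choose compact sets $\tilde Q_j\subset G$ projecting onto $Q_j$. Let $B$ be given by Proposition \ref{prop:double} for $x$ and $\bigcup_j\tilde Q_j$. Since $\Ga$ is discrete, $x$ has a neighborhood $\tilde O$ projecting into $O$ such that, for $\ga'\in\Ga$,
$$
\ga'\tilde OB\cap\tilde Q_j\ne\emptyset\quad\Longrightarrow\quad\ga'xB\cap\tilde Q_j\ne\emptyset\quad\Longrightarrow\quad\ga'\in R_{Q_j}(z).
$$
Take $y,u,\ga$ for $\tilde O$, and put $z':=yU$. If $\ga'z'\in Q_j$, then $\ga'yu'\in\tilde Q_j$ for some $u'\in B\cup uB$. If $u'\in B$, then $\ga'\in R_{Q_j}(z)$. If $u'\in uB$, then $\ga'\ga^{-1}\in R_{Q_j}(z)$, because $\ga yu\in\tilde O$. The claim follows.

\medskip
Fix a metric on $G/U$, and compact sets $Q_0\subset Q_1\subset\cdots$ whose interiors cover $G/U$. Start with any $z_0\in\cG_U$ and a compact neighborhood $O_0$ of it. Given $z_k$ and $O_k$, apply the claim to $z_k$, $\inte O_k$ and $Q_0,\dots,Q_k$ to get $z_{k+1}$ and $\ga_{k+1}$. Put
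$$
W_{k+1}:=\{\id,\ga_1\}\cdot\{\id,\ga_2\}\cdots\{\id,\ga_{k+1}\}.
$$
Choose a compact neighborhood $O_{k+1}$ of $z_{k+1}$ so small that
\begin{itemize}
\item $O_{k+1}$ and $\ga_{k+1}O_{k+1}$ are disjoint subsets of $O_k$;
\item each $wO_{k+1}$ with $w\in W_{k+1}$ has diameter at most $2^{-k}$;
\item $\nu\big((W_{k+1}O_{k+1})^+\big)\le2^{-k}$.
\end{itemize}
The last condition can be met because $\nu$ has no atoms. Then $\mathcal C:=\bigcap_kW_kO_k$ is a Cantor set, and $\mathcal C^+$ is a compact $\nu$-null subset of $\La$.

Consider the $\Ga$-invariant measures
$$
\mu_k:=2^{-k}\sum_{\ga\in\Ga}D_{\ga z_k},
$$
where $D_z$ is the Dirac measure at $z$. Put $F_j:=R_{Q_j}(z_j)$. By induction,
$$
R_{Q_j}(z_k)\subset F_j\cdot\{\id,\ga_{j+1}\}\cdots\{\id,\ga_k\}\qquad\text{for }k>j.
$$
Hence $\mu_k(Q_j)\le\#F_j$ and $Q_j\cap\supp\mu_k\subset F_jW_kO_k$. Also $\mu_k(O_0)\ge1$. So a subsequence of $\mu_k$ converges vaguely to a non-zero $\Ga$-invariant Radon measure $\mu$, whose support $Z$ satisfies
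\begin{equation}\label{eq:support}
Z\cap\inte Q_j\subset F_j\mathcal C\qquad\text{for all }j.
\end{equation}

Any $\Ga$-invariant Radon measure gives the same mass to the $2^k$ sets $\mathcal C\cap wO_k=w(\mathcal C\cap O_k)$, $w\in W_k$. So its restriction to $\mathcal C$ is a multiple of the uniform measure on this Cantor set. It follows that $Z=\Ga\mathcal C$, and that up to scaling $\mu$ is the only $\Ga$-invariant Radon measure on $Z$. In particular, $\mu$ is ergodic. The orbit of any point of $\mathcal C$ meets every set $\mathcal C\cap wO_k$, so $Z$ is $\Ga$-minimal. A finite union of Cantor sets is a Cantor set, so $Z$ is locally a Cantor set by Equation \eqref{eq:support}. Thus $\mu$ defines an exotic measure on $\E_\Ga$. Moreover, $Z^+$ is $\sigma$-compact and $\nu$-null.

Now suppose that countably many such supports $Z_l$ are given. Write $\bigcup_lZ_l^+$ as an increasing union of compact sets $L_k$. Repeat the construction with $\La'$ disjoint from this $\Ga$-invariant null set, and choose each $O_k$ with $O_k^+\cap L_k=\emptyset$. The new support $Z$ has $Z^+$ disjoint from every $Z_l^+$. Hence there are uncountably many exotic measures whose supports have pairwise disjoint projections to $\La$.

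Finally, $P$ is the only flag fixed by $U$, by (U1), hyperconvexity and Lemma \ref{lem:uniqueflag}. So the normalizer of $U$ lies in $P$, and translation by it does not change these projections.
\end{proof}

\section{Anosov homogeneous spaces}\label{sec:apps}

It remains to deduce Theorems \ref{thm:Hitchin}, \ref{thm:product} and \ref{thm:SL7}.

\subsection{Hitchin subgroups}

\begin{lemma}\label{lem:wall}
If $p\ne q$ and $\delta_p=\delta_q$, then $v_p=v_q$ for some $v\in\inte\cL_\Ga$.
\end{lemma}

\begin{proof}
If $\alpha_q\le\alpha_p$ on $\cL_\Ga$, then $\delta_{(\alpha_p+\alpha_q)/2}\ge\delta_p$, contradicting Theorem \ref{thm:PS}(2). By symmetry, $\alpha_p-\alpha_q$ takes both signs on $\cL_\Ga$. So it takes both signs on the convex set $\inte\cL_\Ga$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hitchin}]
Take any normalized pair $(h,u_*)$. The superdiagonal entries of $u_*$ have equal absolute values, so $u_*\in U$ for one choice of sign. This is (U1). By Potrie--Sambarino \cite[Theorem B]{PS17}, $\delta_i=1$ for all $i$. This gives (U3), and also (U2) by Lemma \ref{lem:wall}. Now apply Theorem \ref{thm:exotic}.
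\end{proof}

\subsection{Products of rank-one groups}

\begin{proof}[Proof of Theorem \ref{thm:product}]
In case (2), $v_U=(1,\dots,1)$, so $\exp(\R v_U)$ normalizes $U$. Compatibility is (U1), and (U3) holds for an index $p$ maximizing $\delta_p$ and any $q\ne p$. So Theorem \ref{thm:exotic} applies.

For (1), suppose that some ergodic Radon measure is not supported on a closed orbit. By Theorem \ref{thm:reduction} and its proof, $v_U=(1,\dots,1)$ and there is a recurrent point $[g]\in\E_\Ga$. Since $N$ is abelian, we may translate by $N$ and assume that $g\in\Om$. Let $u_k$ be a return sequence. Then $\kappa(u_k)$ is at bounded distance from both $\kappa(\Ga)$ and $\R v_U$, so $v_U\in\cL_\Ga$.

By Equation \eqref{eq:BQ}, there are $n_k\in\La_g$ with $u_k^{-1}n_k$ bounded. For large $k$, we have $\langle\pi_i(n_k),\pi_i(u_k)\rangle>0$ for all $i$. Hence $\ell^{-1}n_k\ell=u_k$ for some $\ell\in MA$. Then $u_k\in\La_{g\ell}$, so $U$ is compatible with $\Ga$.
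\end{proof}

In the example following Theorem \ref{thm:product}, $\delta_1=\delta_2=1$, so $(1,1)\in\inte\cL_\Ga$ by Lemma \ref{lem:wall}. The diagonal horocycle flow is compatible because $\La$ is the graph of an orientation-preserving homeomorphism of the circle.

\subsection{An exotic horospherical measure}

\begin{proof}[Proof of Theorem \ref{thm:SL7}]
Let $H:=\SL(2,\R)^3$ act factorwise on
$$
V=V_1\oplus V_2\oplus V_3:=\operatorname{Sym}^2\R^2\oplus\R^2\oplus\R^2.
$$
This embeds $H$ in $G:=\SL(V)$. A generator $\omega$ of $\bigwedge^2V_3$ is fixed by $H$. In the simple root coordinates of $H$, the weights of $V$ are $0,\pm b_1,\pm b_2/2,\pm b_3/2$. They are distinct, with a fixed order, on the cone $b_3/2>b_1>b_2/2>0$. This order defines an $H$-equivariant map from $(\R\mathrm P^1)^3$ to the flag variety of $G$, which preserves transversality.

\medskip
\noindent{\bf Step 1.} \emph{The group.} Choose loxodromic $g_1,g_2\in H$ with Jordan projections $(2,3,10)$ and $(3,2,10)$, and with four distinct fixed points in each factor. Both vectors lie in the cone above. So $g_1$ and $g_2$ are loxodromic in $G$, and their attracting and repelling flags are pairwise transverse. Choose loxodromic $g_3,g_4\in G$ such that
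\begin{itemize}
\item the eight attracting and repelling flags of $g_1,\dots,g_4$ are pairwise transverse;
\item $\omega$ avoids the repelling hyperplanes of $g_3^{\pm1}$ and $g_4^{\pm1}$ in $\bigwedge^2V$;
\item $\langle g_3^k,g_4^k\rangle$ is Zariski dense in $G$ for every $k\ge1$.
\end{itemize}
These conditions hold for a Baire generic pair of loxodromic elements. For large $k$, put
$$
\Ga_0:=\langle g_1^k,g_2^k\rangle<H\qquad\text{and}\qquad\Ga:=\langle g_1^k,g_2^k,g_3^k,g_4^k\rangle<G.
$$
The group $\Ga$ is Zariski dense in $G$. The group $\Ga_0$ is Zariski dense in $H$ by Goursat's lemma, since the three translation lengths of $g_1$ are distinct. Both are Schottky groups \cite{Ben97}, and hence are free on these generators and Anosov \cite[Lemma 7.2]{ELO23}.

Each non-trivial coset in $\Ga/\Ga_0$ has a unique representative $\ga$ whose reduced word ends in $g_3^{\pm k}$ or $g_4^{\pm k}$. Apply the letters of $\ga$ to $\omega$ from right to left. For large $k$, each letter at least doubles the norm and moves the vector close to its attracting line, which is away from the repelling hyperplane of the next letter. Hence
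\begin{equation}\label{eq:escape}
\norm{\ga\omega}\to\infty\qquad\text{as }\ga\Ga_0\to\infty\text{ in }\Ga/\Ga_0.
\end{equation}

\medskip
\noindent{\bf Step 2.} \emph{An exotic measure for $\Ga_0$.} Let $N_H=\R^3$ be the maximal horospherical subgroup of $H$. Take a normalized pair $(h,u_*)$ for $\Ga_0<H$, and put
$$
U:=\R u_*+\R(0,0,1)<N_H.
$$
The form $\alpha_1-\alpha_2$ changes sign on $\cL_{\Ga_0}$, which gives (U2). For a reduced word in $g_1^{\pm k},g_2^{\pm k}$, the Cartan projection equals the sum of the Jordan projections of the letters, up to an error per letter which is bounded independently of $k$. So $\kappa_3\ge\kappa_1$ on $\Ga_0$ for large $k$, and $\delta_3\le\delta_1$. Thus (U3) holds with $\{p,q\}=\{1,2\}$.

Theorem \ref{thm:exotic} gives an ergodic $\Ga_0$-invariant Radon measure $\mu_0$ on $H/U$, whose support $Z_0$ is minimal and locally a Cantor set.

\medskip
\noindent{\bf Step 3.} \emph{Making $U$ horospherical.} The group $U$ acts through a one-dimensional quotient, and by a single Jordan block, both on $V_2$ and on the $N_H$-invariant plane in $V_1$. Let $V'\subset V_1\oplus V_2$ be the graph of a $U$-equivariant isomorphism between these two planes. Then $V'$ is invariant under $U$, but not under the second factor of $N_H$.

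Refine $V_3\subset V_3\oplus V'$ to a $U$-invariant full flag, and let $N<G$ be the unipotent radical of its stabilizer. Then $N$ fixes $\omega$. The group $H\cap N$ is unipotent, algebraic, and contains $U$, so it lies in $N_H$ by Lemma \ref{lem:uniqueflag}. It is not all of $N_H$, and hence $H\cap N=U$.

Since $H$ is reductive, $H_{\mathbb C}\ba G_{\mathbb C}$ is an affine variety. Orbits of unipotent groups on affine varieties are closed \cite{Ros61}, and $N$ is transitive on the real points of the orbit of the base point. So $HN$ is closed in $G$, and $H/U\to G/N$ is a closed embedding. We regard $\mu_0$ and $Z_0$ as living on $G/N$.

The continuous function $gN\mapsto\norm{g\omega}$ equals $\norm{\ga\omega}$ on $\ga Z_0$. By Equation \eqref{eq:escape}, the closed sets $\ga Z_0$ with $\ga\in\Ga/\Ga_0$ form a locally finite family. Therefore
$$
\mu:=\sum_{\ga\in\Ga/\Ga_0}\ga_*\mu_0
$$
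is a $\Ga$-invariant Radon measure on $G/N$. Its support $\Ga Z_0$ is locally a Cantor set, and is $\Ga$-minimal because $Z_0$ is $\Ga_0$-minimal. A $\Ga$-invariant Borel set or its complement is $\mu_0$-null, and then also $\mu$-null. So $\mu$ is ergodic, and it defines an exotic measure for $N$.
\end{proof}

\appendix
\section{A derivative computation}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:derivative}]
Since $\chi(n_3)=0$, we have $(\pi_p,\pi_q)(n_3)=\rho\,(X_p,X_q)$ for some $\rho\in\R$. Hyperconvexity, applied to $n_3\in\La_g$ and to $n_2^{-1}n_3\in\La_{gn_2}$, gives $\rho\ne0,1$. Fix a non-zero $Y\in\fg_{-\alpha_p}$. A dot denotes the derivative at $s=0$ along $n\mapsto n^{sY}$.

\medskip
\noindent\emph{Case} (P). Only the $p$-th factor of $N$ moves. It moves along a special conformal vector field $\Theta(x)=2\langle y,x\rangle x-\norm x^2y$ on $\R^{d_p-1}$, with $y\ne0$. This field is homogeneous of degree two, and $\norm{\Theta(x)}=\norm x^2\norm y$. Hence
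$$
\dot F=\Theta(\rho X_p)-\rho\,\Theta(X_p)=(\rho^2-\rho)\,\Theta(X_p)\ne0.
$$

\medskip
\noindent\emph{Case} (H). Write $x(n):=n_{p,p+1}$ and $y(n):=n_{q,q+1}$. After conjugating by a diagonal matrix, we may assume that $x(n_2)=y(n_2)=1$ and $x(n_3)=y(n_3)=\rho$. We may take $Y$ to be the elementary matrix $E_{p+1,p}$.

Differentiating $\exp(-sY)n\in n^{sY}P^-$, we see that $-n^{-1}\dot n$ is the strictly upper triangular part of $n^{-1}Yn$. The $(i,j)$ entry of $n^{-1}Yn$ is $(n^{-1})_{i,p+1}\,n_{p,j}$. So $\dot x=x^2$ and $\dot y=-\varphi$, where
$$
\varphi(n):=\begin{cases}n_{p,p+2}&\text{if }q=p+1,\\ n_{p-1,p}\,n_{p,p+1}-n_{p-1,p+1}&\text{if }q=p-1,\\0&\text{otherwise.}\end{cases}
$$
As $F=x(n_3)-x(n_2)y(n_3)/y(n_2)$, we obtain
$$
\dot F=\rho^2-\rho+\Delta,\qquad\text{where }\Delta:=\varphi(n_3)-\rho\,\varphi(n_2).
$$
If $|p-q|\ge2$, then $\Delta=0$ and we are done.

Suppose that $|p-q|=1$. It suffices to show that $\Delta$ has the sign of $\rho^2-\rho$. By Equation \eqref{eq:positive}, the three numbers
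$$
\theta_2:=\varphi(n_2),\qquad\theta_3:=\frac{\varphi(n_3)}{\rho^2},\qquad\theta:=\frac{\varphi(n_2^{-1}n_3)}{(\rho-1)^2}
$$
lie in $(0,1)$. Matrix multiplication gives $\varphi(nn')=\varphi(n)+\varphi(n')+x(n)y(n')$. Hence $\varphi(n_3)=\theta_2+(\rho-1)^2\theta+(\rho-1)$, and
$$
\frac\Delta\rho=\rho\,\theta_3-\theta_2,\qquad\frac\Delta{\rho-1}=1-\theta_2+(\rho-1)\theta.
$$
The first identity gives $\Delta>0$ for $\rho<0$, and the second gives $\Delta>0$ for $\rho>1$. Subtracting the first from the second, we get
$$
\frac\Delta{\rho^2-\rho}=1-\rho\,\theta_3-(1-\rho)\theta,
$$
which is positive for $0<\rho<1$.
\end{proof}

\begin{thebibliography}{DFLM25}

\bibitem[Ben97]{Ben97} Y.~Benoist. Propri\'et\'es asymptotiques des groupes lin\'eaires. \emph{Geom. Funct. Anal.}, 7:1--47, 1997.

\bibitem[BS93]{BS93} C.~Bishop and T.~Steger. Representation-theoretic rigidity in $\PSL(2,\R)$. \emph{Acta Math.}, 170:121--149, 1993.

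\bibitem[Bur90]{Bur90} M.~Burger. Horocycle flow on geometrically finite surfaces. \emph{Duke Math. J.}, 61:779--803, 1990.

\bibitem[Bur93]{Bur93} M.~Burger. Intersection, the Manhattan curve, and Patterson--Sullivan theory in rank 2. \emph{Int. Math. Res. Not.}, (7):217--225, 1993.

\bibitem[CK25]{CK25} I.~Choi and D.~M. Kim. Classification of horospherical invariant measures in higher rank: Teaser. arXiv preprint, 2025.

\bibitem[CK26]{CK26} I.~Choi and D.~M. Kim. Classification of horospherical invariant measures in higher rank: The Full Story. arXiv:2601.22668, 2026.

\bibitem[CS23]{CS23} M.~Chow and P.~Sarkar. Local mixing of one-parameter diagonal flows on Anosov homogeneous spaces. \emph{Int. Math. Res. Not.}, 2023. arXiv:2105.11377.

\bibitem[CSW20]{CSW20} J.~Chaika, J.~Smillie, and B.~Weiss. Tremors and horocycle dynamics on the moduli space of translation surfaces. arXiv:2004.04027, 2020.

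\bibitem[CZZ24]{CZZ24} R.~Canary, T.~Zhang, and A.~Zimmer. Patterson--Sullivan measures for transverse subgroups. \emph{J. Mod. Dyn.}, 20:319--377, 2024.

\bibitem[Dan81]{Dan81} S.~G. Dani. Invariant measures and minimal sets of horospherical flows. \emph{Invent. Math.}, 64:357--385, 1981.

\bibitem[DFLM25]{DFLM25} F.~Dal'Bo, J.~Farre, O.~Landesberg, and Y.~Minsky. Weaving geodesics and new phenomena in horocyclic dynamics. arXiv:2510.24609, 2025.

\bibitem[DO25]{DO25} S.~Dey and H.~Oh. Fractal closures of geodesic planes in Hitchin manifolds. arXiv:2509.17915, 2025.

\bibitem[Eff65]{Eff65} E.~G. Effros. Transformation groups and $C^*$-algebras. \emph{Ann. of Math.}, 81:38--55, 1965.

\bibitem[ELO23]{ELO23} S.~Edwards, M.~Lee, and H.~Oh. Anosov groups: local mixing, counting and equidistribution. \emph{Geom. Topol.}, 27:513--573, 2023.

\bibitem[FG06]{FG06} V.~Fock and A.~Goncharov. Moduli spaces of local systems and higher Teichm\"uller theory. \emph{Publ. Math. IH\'ES}, 103:1--211, 2006.

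\bibitem[Fur73]{Fur73} H.~Furstenberg. The unique ergodicity of the horocycle flow. In \emph{Recent advances in topological dynamics}, Lecture Notes in Math. 318, pages 95--115. Springer, 1973.

\bibitem[Gli61]{Gli61} J.~Glimm. Locally compact transformation groups. \emph{Trans. Amer. Math. Soc.}, 101:124--138, 1961.

\bibitem[GW12]{GW12} O.~Guichard and A.~Wienhard. Anosov representations: domains of discontinuity and applications. \emph{Invent. Math.}, 190:357--438, 2012.

\bibitem[KLP17]{KLP17} M.~Kapovich, B.~Leeb, and J.~Porti. Anosov subgroups: dynamical and geometric characterizations. \emph{Eur. J. Math.}, 3:808--898, 2017.

\bibitem[Lab06]{Lab06} F.~Labourie. Anosov flows, surface groups and curves in projective space. \emph{Invent. Math.}, 165:51--114, 2006.

\bibitem[LL22]{LL22} O.~Landesberg and E.~Lindenstrauss. On Radon measures invariant under horospherical flows on geometrically infinite quotients. \emph{Int. Math. Res. Not.}, (15):11602--11641, 2022.

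\bibitem[LLLO23]{LLLO23} O.~Landesberg, M.~Lee, E.~Lindenstrauss, and H.~Oh. Horospherical invariant measures and a rank dichotomy for Anosov groups. \emph{J. Mod. Dyn.}, 19:331--362, 2023.

\bibitem[LO23]{LO23} M.~Lee and H.~Oh. Invariant measures for horospherical actions and Anosov groups. \emph{Int. Math. Res. Not.}, (19):16226--16295, 2023.

\bibitem[LO24a]{LO24a} M.~Lee and H.~Oh. Ergodic decompositions of geometric measures on Anosov homogeneous spaces. \emph{Israel J. Math.}, 260:195--234, 2024.

\bibitem[LO24b]{LO24b} M.~Lee and H.~Oh. Orbit closures of unipotent flows for hyperbolic manifolds with Fuchsian ends. \emph{Geom. Topol.}, 28, 2024. arXiv:1902.06621.

\bibitem[MMO16]{MMO16} C.~McMullen, A.~Mohammadi, and H.~Oh. Horocycles in hyperbolic 3-manifolds. \emph{Geom. Funct. Anal.}, 26:961--973, 2016.

\bibitem[MO15]{MO15} A.~Mohammadi and H.~Oh. Ergodicity of unipotent flows and Kleinian groups. \emph{J. Amer. Math. Soc.}, 28:531--577, 2015.

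\bibitem[MS19]{MS19} F.~Maucourant and B.~Schapira. On topological and measurable dynamics of unipotent frame flows for hyperbolic manifolds. \emph{Duke Math. J.}, 168:697--747, 2019.

\bibitem[PS17]{PS17} R.~Potrie and A.~Sambarino. Eigenvalues and entropy of a Hitchin representation. \emph{Invent. Math.}, 209:885--925, 2017.

\bibitem[PSW21]{PSW21} M.~B. Pozzetti, A.~Sambarino, and A.~Wienhard. Conformality for a robust class of non-conformal attractors. \emph{J. Reine Angew. Math.}, 774:1--51, 2021.

\bibitem[Qui02]{Qui02} J.-F. Quint. Mesures de Patterson--Sullivan en rang sup\'erieur. \emph{Geom. Funct. Anal.}, 12:776--809, 2002.

\bibitem[Rat91]{Rat91} M.~Ratner. On Raghunathan's measure conjecture. \emph{Ann. of Math.}, 134:545--607, 1991.

\bibitem[Rob03]{Rob03} T.~Roblin. Ergodicit\'e et \'equidistribution en courbure n\'egative. \emph{M\'em. Soc. Math. Fr.}, 95, 2003.

\bibitem[Ros61]{Ros61} M.~Rosenlicht. On quotient varieties and the affine embedding of certain homogeneous spaces. \emph{Trans. Amer. Math. Soc.}, 101:211--223, 1961.

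\bibitem[Sar04]{Sar04} O.~Sarig. Invariant Radon measures for horocycle flows on abelian covers. \emph{Invent. Math.}, 157:519--551, 2004.

\bibitem[Vee77]{Vee77} W.~A. Veech. Unique ergodicity of horospherical flows. \emph{Amer. J. Math.}, 99:827--859, 1977.

\bibitem[Win15]{Win15} D.~Winter. Mixing of frame flow for rank one locally symmetric spaces and measure classification. \emph{Israel J. Math.}, 210:467--507, 2015.

\end{thebibliography}

\end{document}
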